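\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hM}{\widehat M}
\newcommand{\dd}{\mathbf d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ave}{Ave}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
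\numberwithin{equation}{section}

\title[Local rigidity without tame estimates]{Local rigidity of parabolic actions on semisimple homogeneous spaces without tame estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a smooth local rigidity theorem for discrete and continuous homogeneous actions on compact irreducible quotients of semisimple Lie groups. It gives transversal local rigidity for every lattice in the upper unipotent subgroup of $\SL(2,\R)^n$, $n\ge2$. It also gives local rigidity up to automorphisms for every horospherical subgroup of a simple group that contains two strongly orthogonal root groups, and for all lattices in such a subgroup. The coboundary operators need not have tame inverses. In their place we use a splitting with two frequency scales, obtained from the spectral gap.
\end{abstract}

\maketitle
\tableofcontents

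\section{Introduction}

Perturbations of higher rank abelian actions with enough hyperbolicity are well understood, through the work of Katok and Spatzier \cite{KSp2}, Damjanovi\'c and Katok \cite{DK1}, and Vinhage and Wang \cite{VW}. A parabolic action has no stable or unstable foliations, and the known approach to its perturbations is a KAM iteration in the spirit of Moser \cite{Mo}. Parabolic actions were treated in this way by Damjanovi\'c and Katok on $\Gamma\backslash\SL(2,\R)^2$ in continuous time \cite{DK2}, by Damjanovi\'c and Tanis on Heisenberg nilmanifolds in discrete time \cite{DT2}, and by Damjanovi\'c, Fayad and Saprykina on tori \cite{DFS}.

The iteration needs a \emph{splitting}: a cochain that is nearly a cocycle has to be near a coboundary, up to a finite dimensional correction. The splitting is normally required to be tame, that is, to lose a fixed number of derivatives. On semisimple quotients this can fail. For unipotent $\Z^2$ actions on $\Gamma\backslash\SL(2,\R)^2$, Damjanovi\'c and Tanis \cite{DT1} found a splitting whose loss is proportional to the regularity, and Tanis and Wang \cite{TW1,TW2} showed that tame estimates are false for horocycle maps. The local classification of these actions was left open in \cite[\S5]{DT1} and again in \cite[\S1]{DT2}.

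The strongest semisimple results we know of are those of Z.~J.~Wang \cite{W}, who works with estimates that are tame in some directions only. They concern actions of $\R^k$. They require $G$ to have a factor $\SL(n,\R)$, and the acting group to contain suitable root groups of that factor. In particular, she proved that the abelian subgroups of maximal dimension in $\SL(n,\R)$ act locally rigidly when $n\ge6$, and left $n=4,5$ open.

In this paper we prove a local rigidity theorem that needs no tame splitting. The ambient semisimple group may be of any type, and the acting group may be discrete and need not be abelian. The theorem settles the problem of \cite{DT1,DT2} and the two remaining cases of Wang's question. For $\SL(n,\R)$, $n\ge4$, it determines exactly which horospherical subgroups, and which lattices in them, act locally rigidly. To our knowledge these are the first local rigidity results for discrete parabolic actions on semisimple quotients.

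The proof rests on a regularity phenomenon. Let $u$ be a nilpotent element that acts nontrivially on a subalgebra $\fs\cong\mathfrak{sl}(2,\R)$. If $h$ is smooth along $\fs$ and $uh$ is smooth, then $h$ is smooth. The corresponding estimate is not tame, but \emph{all the extra derivatives are taken along $\fs$}. A second generator that centralizes $\fs$ produces approximate solutions with no loss along $\fs$. We therefore run the iteration with frequencies of size $r$ along $\fs$ and of size $r^K$ in the other directions. When $K$ is large, the non-tame loss hardly changes the larger scale, and the iteration converges.

\subsection{Setting}

Let $G$ be a connected semisimple Lie group with finite center and no compact factors, let $\Gamma$ be an irreducible cocompact lattice, and let $M=\Gamma\backslash G$. All actions are on the right, and elements of Lie algebras are regarded as vector fields.

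Let $\fl\subset\fg$ be a subalgebra, $L$ the simply connected group with Lie algebra $\fl$, and $\iota:L\to G$ the resulting homomorphism. Let $A\subset L$ be a closed subgroup such that $B=A\backslash L$ is compact and has an invariant probability measure. The main cases are $A=L$, and $A$ a lattice in a nilpotent group $L$. We study the action
\[
\rho(a)x=x\,\iota(a),\qquad a\in A,\ x\in M,
\]
under the following higher rank condition.
\begin{itemize}
\item[(HR)] There are commuting elements $u,v\in\fl$ and a subalgebra $\fs\cong\mathfrak{sl}(2,\R)$ of $\fg$ such that $\ad u$ is nilpotent on $\fg$, the group $\exp(\R v)$ is unbounded in $G$, and
\[
0\ne[u,\fs]\subset\fs,\qquad [v,\fs]=0 .
\]
\end{itemize}
By the Jacobson--Morozov theorem, (HR) holds if $\fl$ contains nonzero nilpotent elements of two different simple factors. It holds if $\fl$ contains a nonzero nilpotent element commuting with a nonzero $\R$-diagonalizable one. It also holds if $\fl$ contains nonzero root vectors for two restricted roots $\alpha,\alpha'$ that are \emph{strongly orthogonal}, meaning that neither of $\alpha\pm\alpha'$ is a root or zero. In the last case $\fs$ is generated by a vector $u\in\fg_\alpha$ and its image under the Cartan involution.

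We assume (HR) throughout. On $\fs$ we have $\ad u=\ad U$ for a nonzero nilpotent $U\in\fs$. Complete it to a basis of $\fs$ with
\[
[X,U]=2U,\qquad [X,V]=-2V,\qquad [U,V]=X .
\]

Our estimates take place on the suspension $\hM=B\times M$, a homogeneous space with Lie algebra $\hat\fg=\fl\oplus\fg$. We regard $\fs$ as lying in the second summand, and put $\hat y=(y,y)$ for $y\in\fl$. Averaging over $M$ defines a projection $\Ave:C^\infty(\hM)\to C^\infty(B)$, which commutes with $\hat\fg$.

Write $\|w\|$ for the $L^2(\hM)$ norm. For a subalgebra $\mathfrak q\subset\hat\fg$ with a fixed basis, let $\|w\|^{\mathfrak q}_k$ be the maximum of $\|Dw\|$ over words $D$ of length at most $k$ in that basis. Fix a basis $Y_1,\dots,Y_N$ of $\hat\fg$, and write $\|w\|_k$ for the Sobolev norm $\|w\|_k^{\hat\fg}$. Given an exponent $K\ge1$ and a scale $r\ge1$, define $\|w\|_{k,r}$ in the same way, using words in the \emph{rescaled fields}
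\[
r^{-1}U,\quad r^{-1}X,\quad r^{-1}V,\qquad r^{-K}Y_1,\ \dots,\ r^{-K}Y_N .
\]
Thus $\|w\|^\fs_k\le r^k\|w\|_{k,r}$ and $\|w\|_k\le r^{Kk}\|w\|_{k,r}$. The bracket of two rescaled fields is a combination of rescaled fields, with coefficients bounded independently of $r$.

\subsection{Results on cohomological rigidity}

For an $A$-module $\cV$, let $H^1(A,\cV)$ be the space of smooth maps $\gamma:A\to\cV$ with $\gamma(aa')=\gamma(a)+a\gamma(a')$, modulo those of the form $\gamma(a)=w-aw$.

\begin{theorem}\label{t:coh}
The inclusions $\R\subset C^\infty(M)$ and $\fg\subset\mathrm{Vect}^\infty M$ induce isomorphisms
\[
H^1(A,\R)\cong H^1(A,C^\infty(M)),\qquad H^1(A,\fg)\cong H^1(A,\mathrm{Vect}^\infty M).
\]
\end{theorem}

This follows from a quantitative statement. For a finite dimensional $\fl$-module $E$, let $y\in\fl$ act on $C^\infty(\hM,E)$ by $\nabla_y=\hat y+y_E$. The cochains $C^i(E)=\Lambda^i\fl^*\otimes C^\infty(\hM,E)$ form the Chevalley--Eilenberg complex, which begins with
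\[
\dd H(y)=\nabla_yH,\qquad \dd F(y,y')=\nabla_yF(y')-\nabla_{y'}F(y)-F([y,y']).
\]
Let $C^i_0(E)$ be the kernel of $\Ave$.

\begin{theorem}\label{t:split}
Suppose that $u$ acts nilpotently on $E$. There is $\theta_1\in(0,1)$ with the following property. Let $\beta\in(0,1]$, and let $K$ be large enough in terms of $\beta$. Then there is $c>0$ such that for every $b>0$ there are an integer $k$ and linear maps $\cT_r:C_0^1(E)\to C_0^0(E)$, $r\ge1$, satisfying
\begin{align}
\|F-\dd\cT_rF\|&\le C\,r^{c-\theta_1b}\,\cN,\label{e:s1}\\
\|\cT_rF\|_{j,r^{1+\beta}}&\le C_j\,r^{c}\,\cN\qquad\text{for all }j\ge0,\label{e:s2}
\end{align}
where $\cN=\|F\|_{k,r}+r^b\|\dd F\|$. The constants $C,C_j$ do not depend on $r$ or $F$.
\end{theorem}

The order of the quantifiers is what makes the iteration work. The gain $\theta_1$ does not depend on $\beta$, and the loss $c$ does not depend on $b$.

\begin{remark}
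Abelian cases of Theorem~\ref{t:coh} are due to Mieczkowski \cite{Mi}, Ram\'irez \cite{Ra}, Damjanovi\'c and Tanis \cite{DT1}, and Tanis and Wang \cite{TW2}. Condition (HR) is modeled on the hypotheses of \cite{Ra} and on the friendly pairs of \cite{W}. Removing obstructions by means of a second generator, and differentiating solutions along centralizers and contracted directions, are ideas that go back to \cite{KSp1}. Smoothing along subgroups is central to \cite{W}. Mixing estimates have replaced explicit harmonic analysis in KAM schemes for partially hyperbolic actions, for instance in \cite{SY}.
\end{remark}

\subsection{Transversal and strong local rigidity results}

Two smooth actions of $A$ are $C^k$ close if they are $C^k$ close as maps $A\times M\to M$ over a large fixed compact subset of $A$. Continuity of a family of actions refers to $C^\infty$ convergence on compact sets.

\begin{theorem}\label{t:main}
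Assume {\rm(HR)}. Let $\iota_\lambda:A\to G$, $\lambda\in\R^{n_1}$, be a smooth family of homomorphisms with $\iota_0=\iota|_A$, and let $\rho^\lambda$ be the corresponding actions on $M$. Let $\phi_\mu$, $\mu\in\R^{n_2}$, be a smooth family of automorphisms of $L$ with $\phi_0=\id$. Suppose that the cocycles tangent at $0$ to the families $\iota_\lambda$ and $\iota\circ\phi_\mu|_A$ together span $H^1(A,\fg)$.

Then there is $k$ such that the following holds for every $\varrho>0$. Let $\tilde\rho^\lambda$, $|\lambda|\le\varrho$, be a continuous family of smooth actions that is sufficiently $C^k$ close to $\rho^\lambda$, uniformly in $\lambda$. Then there are $\lambda,\mu$ of norm at most $\varrho$ such that $\tilde\rho^\lambda$ is $C^\infty$ conjugate to the action $x\mapsto x\,\iota(\phi_\mu(a))$.
\end{theorem}

For $n_2=0$ this is \emph{transversal local rigidity} in the sense of \cite{DK2,DT2}, with no differentiability in $\lambda$ required of the perturbed family. For $n_1=0$ no family of perturbations is involved: every smooth action close to $\rho$ is smoothly conjugate to a homogeneous one. We then call $\rho$ \emph{locally rigid up to automorphisms of $L$}.

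\begin{corollary}\label{c:sl2}
Let $G=\SL(2,\R)^n$, $n\ge2$, and let $U_i,V_i$ be the standard upper and lower nilpotent elements of the $i$-th factor. Let $A$ be any lattice in $\R^n$. The action of $A$ through $\iota(a)=\exp\sum a_iU_i$ is transversally locally rigid with respect to the $n^2$-dimensional family
\[
\iota_\lambda(a)=\exp\sum_i\Big(a_i+\sum_{j\ne i}\lambda_{ij}a_j\Big)(U_i+\lambda_{ii}V_i).
\]
\end{corollary}

\begin{corollary}\label{c:horo}
Let $G$ be simple, let $L$ be the unipotent radical of a proper parabolic subgroup $P$, and let $A$ be any closed cocompact subgroup of $L$, for example $L$ itself or a lattice.
\begin{enumerate}
\item If $\fl$ contains the root spaces of two strongly orthogonal restricted roots, then $\rho$ is locally rigid up to automorphisms of $L$.
\item If $G=\SL(n,\R)$, $n\ge4$, then $\rho$ is locally rigid up to automorphisms of $L$ if and only if $P$ is not the stabilizer of a line or of a hyperplane.
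\end{enumerate}
\end{corollary}

\begin{remark}
Question $(Q_3)$ of \cite{W} is the case in which $A=L$ and $P$ is the stabilizer of a subspace of dimension $\lfloor n/2\rfloor$. Condition (HR) does not cover all higher rank parabolic actions. It fails for the maximal unipotent subgroup of $\SL(3,\R)$, about which we make no claim.
\end{remark}

\subsection{Structure of the paper}

Section~\ref{s:lin} is linear. Its main step is the regularity estimate of Proposition~\ref{p:reg}, from which we derive Theorems~\ref{t:split} and~\ref{t:coh}. Section~\ref{s:kam} contains the iteration and the proofs of Theorem~\ref{t:main} and its corollaries. A computation in the enveloping algebra of $\fs$ is left to the appendix.

\section{Proofs of Theorems~\ref{t:coh} and~\ref{t:split}}\label{s:lin}

For later use we allow, more generally,
\begin{equation}\label{e:phi}
\hat y=(\phi^{-1}y,\,y),
\end{equation}
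where $\phi$ ranges over a compact neighborhood of the identity in $\mathrm{Aut}(\fl)$. The following facts hold for every such $\phi$: $\ad\hat u$ is nilpotent and equals $\ad U$ on $\fs$, and $\hat v$ commutes with $\hat u$ and $\fs$. All estimates will be uniform in $\phi$.

The letters $C$ and $c$ denote constants that may change from line to line. They never depend on $r$ or on the functions being estimated. Exponents written $c$ may depend on $\beta$ and $K$, but not on $b$ or on the order of a norm.

\subsection{Interpolation and decay of matrix coefficients}

Let $|\cdot|$ be a norm equivalent to the $L^2$ norm. Let $Z_1,\dots,Z_m\in\hat\fg$ be fields whose flows satisfy $|e^{\tau Z_i}w|\le C_0|w|$ for $|\tau|\le1$, and let $|w|_j$ be the maximum of $|Dw|$ over words of length at most $j$ in these fields. Taylor's formula gives $|w|_1^2\le C|w||w|_2$. Applying this to derivatives of $w$ and iterating, we get
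\begin{equation}\label{e:int}
|w|_j\le C(k,C_0)\,|w|^{1-j/k}|w|_k^{j/k},\qquad 0\le j\le k .
\end{equation}
In particular \eqref{e:int} holds for all the norms defined so far, uniformly in $r$.

\begin{lemma}\label{l:res}
There are $\kappa\in(0,1/2)$ and $k_0$ such that the following holds. If $\Ave w=0$, $0<\eta\le1$ and $|\mathrm{Re}\,\zeta|\ge\eta$, then
\[
\|\eta(\hat v+\zeta)^{-1}w\|\le C\eta^\kappa\|w\|_{k_0},\qquad
\|\eta(Z+\zeta)^{-1}w\|\le C_Z\,\eta^\kappa\|w\|^\fs_1,
\]
where $Z$ is $\hat u$ or a conjugate of $X$ in $\fs$.
\end{lemma}

\begin{proof}
The representation $\pi$ of $G$ on $L^2_0(M)$ has a strong spectral gap \cite[Introduction]{KS}. Consequently \cite[\S3]{KM}, there are $\kappa_0>0$ and $k_0$ such that
\[
|\langle\pi(g)w,w'\rangle|\le C\|\Ad g\|^{-\kappa_0}\|w\|_{k_0}\|w'\|_{k_0}.
\]
Let $G_\fs$ be the connected subgroup with Lie algebra $\fs$; it has finite center. A dense set of vectors has matrix coefficients in $L^q(G_\fs)$ for some finite $q$. By \cite{CHH}, the coefficients of unit weight vectors for a maximal compact subgroup of $G_\fs$ are then bounded by a fixed positive power of the Harish-Chandra function. Summing over the weights with the Cauchy--Schwarz inequality gives, for some $\kappa_1>0$,
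\[
|\langle\pi(g)w,w'\rangle|\le C\|\Ad g\|^{-\kappa_1}\|w\|^\fs_1\|w'\|^\fs_1,\qquad g\in G_\fs .
\]

Apply these bounds in the fibers and integrate over $B$. An unbounded one-parameter subgroup of $\Ad G$ grows at least linearly. Also $e^{\tau\hat u}=e^{\tau U}e^{\tau(\hat u-U)}$, and the last factor preserves $\|\cdot\|_1^\fs$. So for each field $Z$ in the statement, including $\hat v$,
\[
|\langle e^{\tau Z}w,w\rangle|\le Ca^2|\tau|^{-2\kappa},
\]
where $a$ is the corresponding norm of $w$. Writing the resolvent as a Laplace transform of the flow, we obtain
\[
\|\eta(Z+\zeta)^{-1}w\|^2\le Ca^2\eta^2\int_0^\infty\!\!\int_0^\infty e^{-\eta(\tau+\sigma)}|\tau-\sigma|^{-2\kappa}\,d\tau\,d\sigma\le Ca^2\eta^{2\kappa}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:poin}
If $\Ave w=0$ and $0<\eta\le1$, then
\begin{equation}\label{e:p1}
\|w\|\le\eta^{-1}\|\hat uw\|+C\eta^\kappa\|w\|_1^\fs .
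\end{equation}
If $\nu$ is a nilpotent endomorphism of a finite dimensional space, there is $\theta>0$ such that all functions $W$ with values in that space and $\Ave W=0$ satisfy
\begin{equation}\label{e:p2}
\|W\|\le C\|(\hat u+\nu)W\|^\theta\,\|W\|_1^{1-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{e:p1}, write $w=(\hat u+\eta)^{-1}\hat uw+\eta(\hat u+\eta)^{-1}w$. For \eqref{e:p2}, assume $\|W\|_1=1$. Optimizing over $\eta$ gives $\|w\|\le C\|\hat uw\|^{\kappa/(1+\kappa)}$ for each coordinate $w$ of $W$. Apply this to one coordinate after another, in a basis in which $\nu$ is strictly triangular.
\end{proof}

\subsection{From regularity along $\fs$ to regularity in all directions}

For an even integer $\ell\ge2$ and $0<t\le1$, consider Peetre's interpolation norm
\[
|w|_{(\ell,t)}=\inf\{\|w'\|+t\|w''\|_\ell:\ w=w'+w''\}.
\]
It is equivalent to $\|w\|$, and it is at most $\min(\|w\|,t\|w\|_\ell)$. It is small when $w$ is concentrated on frequencies well below $t^{-1/\ell}$. We call $w$ \emph{$\fs$-smooth} if all the norms $\|w\|_k^\fs$ are finite.

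\begin{proposition}\label{p:reg}
There is $\theta_0\in(0,1)$, independent of $\ell$, with the following property. If $h$ and $\hat uh$ are $\fs$-smooth and $\Ave h=0$, then for all $t\in(0,1]$
\[
|h|_{(\ell,t)}\le C_\ell\,|\hat uh|_{(\ell,t)}^{\theta_0}\big(\|h\|^\fs_{30\ell}+\|\hat uh\|^\fs_{30\ell}\big)^{1-\theta_0}.
\]
\end{proposition}

The idea is that, modulo functions that are small in this norm, $h$ generates a finite dimensional $\fs$-module. Its highest weight vectors solve equations over hyperbolic flows, and are therefore regular in many directions.

Let $\cU$ be the enveloping algebra of $\fs$, and $\cU_d$ the subspace of elements of degree at most $d$. Let $I_d$ be the span of the products $D'U^\ell D$ with $D,D'\in\cU$ and $\deg D+\deg D'\le d$. The adjoint action of $\fs$ on $\hat\fg$ integrates to an action $\Ad$ of $\SL(2,\R)$. The next lemma is proved in the appendix.

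\begin{lemma}\label{l:alg}
Let $O\subset\SL(2,\R)$ be open and nonempty. There are finitely many $D_i\in\cU_{2\ell}$, $g_i\in O$ and integers $j_i\ge0$ such that
\[
1-\sum_iD_i\in I_{9\ell},\qquad (\Ad(g_i)X-j_i)D_i\in I_{9\ell}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
Write $|\cdot|=|\cdot|_{(\ell,t)}$. Normalize $h$ so that $\|h\|^\fs_{30\ell}+\|\hat uh\|^\fs_{30\ell}=1$, and put $\delta=|\hat uh|$. Then $0<\delta\le1$, positivity being a consequence of \eqref{e:p1}. Call a number \emph{small} if it is at most $C_\ell\delta^\theta$, with $\theta>0$ independent of $\ell,t,h$. Call a function $w$ small if $|w|$ is. The exponent $\theta$ will be lowered only a fixed number of times.

The flows of $U,X,V$ are bounded for $|\cdot|$ on bounded time intervals, uniformly in $t$. Since $\ad\hat u$ is nilpotent,
\begin{equation}\label{e:growth}
|e^{\tau\hat u}w|\le C_\ell(1+|\tau|)^{N\ell}|w|.
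\end{equation}
By \eqref{e:int}, for fixed $D,D'\in\cU_{10\ell}$ we have
\begin{equation}\label{e:step0}
|D\hat uh|\le C\delta^{1/2},\qquad |D'Dh|\le C|Dh|^{1/2}.
\end{equation}
Let $\partial$ be the derivation $\ad U$ of $\cU$.

\smallskip
\emph{Step 1: $(\partial^jD)h$ is small for $D\in\cU_{10\ell}$ and $j\ge\ell$.}
The element $D_\tau=e^{\tau\partial}D$ is a polynomial in $\tau$ of degree at most $20\ell$, and $e^{\tau\hat u}D=D_\tau e^{\tau\hat u}$. Hence
\[
D_\tau h=e^{\tau\hat u}Dh-\int_0^\tau e^{\sigma\hat u}D_{\tau-\sigma}\,\hat uh\,d\sigma .
\]
The first term on the right is bounded in $L^2$, by unitarity. By \eqref{e:growth} and \eqref{e:step0}, for $T\ge1$ and $|\tau|\le T$,
\[
|D_\tau h|\le C+CT^{(N+21)\ell}\delta^{1/2}.
\]
Choose $T$ with $T^{(N+21)\ell}=\delta^{-1/2}$. The polynomial $\tau\mapsto D_\tau h$ is then bounded by $C$ on $[-T,T]$, so its $j$-th coefficient has norm at most $CT^{-j}$. For $j\ge\ell$ this is at most $C\delta^{1/(2N+42)}$.

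\smallskip
\emph{Step 2: every element of $I_{9\ell}$ maps $h$ to a small function.}
The element $\partial^{2\ell}(V^\ell)$ is a nonzero multiple of $U^\ell$. For $D\in\cU_{9\ell}$,
\[
\partial^{2\ell}(V^\ell)\,D=\sum_{i=0}^{2\ell}(-1)^i\binom{2\ell}{i}\,\partial^{2\ell-i}\big(V^\ell\,\partial^iD\big).
\]
Step 1 applies to the terms with $i\le\ell$. By the Leibniz rule, the other terms are combinations of products $D'\partial^jD$ with $D'\in\cU_\ell$ and $j>\ell$. Step 1 and \eqref{e:step0} apply to those. Thus $U^\ell Dh$ is small, and one more use of \eqref{e:step0} finishes this step.

\smallskip
\emph{Step 3: weight vectors.}
For $g\in\SL(2,\R)$ put $X_g=\Ad(g)X$. Let $\fp_g\subset\hat\fg$ be the sum of the eigenspaces of $\ad X_g$ with nonnegative eigenvalues, equipped with an eigenbasis. Suppose that $w=Dh$ with $D\in\cU_{2\ell}$, that $j\ge0$, and that $|(X_g-j)w|\le C\delta^\theta$. We claim that
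\begin{equation}\label{e:step3}
w=w'+w''\quad\text{with}\quad\|w'\|+t\|w''\|_\ell^{\fp_g}\ \text{ small}.
\end{equation}
Write $(X_g-j)w=f'+f''$ with $\|f'\|+t\|f''\|_\ell\le C\delta^\theta$. Put $\eta=\delta^{\theta/2}$ and
\[
\mathcal R=(X_g-j-\eta)^{-1}=-\int_0^\infty e^{-(j+\eta)\tau}e^{\tau X_g}\,d\tau .
\]
If $[X_g,Y]=aY$, then $Ye^{\tau X_g}=e^{-a\tau}e^{\tau X_g}Y$. So $\mathcal R$ has norm at most $\eta^{-1}$ for both $\|\cdot\|$ and $\|\cdot\|^{\fp_g}_\ell$. Take $w''=\mathcal Rf''$ and $w'=\mathcal Rf'-\eta\mathcal Rw$. Lemma~\ref{l:res} gives $\|\eta\mathcal Rw\|\le C\eta^\kappa$, and \eqref{e:step3} follows.

\smallskip
\emph{Step 4: conclusion.}
Let $\mathcal C_g$ be the closed cone of nonzero covectors on $\hM$ that annihilate $\fp_g$. Let $g_+$ be the identity, and let $g_-$ be a Weyl element, so that $X_{g_-}=-X$. Since $\fp_{g_+}+\fp_{g_-}=\hat\fg$, the cones $\mathcal C_{g_+}$ and $\mathcal C_{g_-}$ are disjoint. Choose pseudodifferential operators $\Xi_\pm$ of order zero with $\Xi_++\Xi_-=1$, such that the essential support of $\Xi_\pm$ misses $\mathcal C_{g_\pm}$. By compactness it misses $\mathcal C_g$ for all $g$ in a neighborhood $O_\pm$ of $g_\pm$.

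Because $\ell$ is even, the sum of the $\ell$-th powers of a basis of $\fp_g$ is elliptic outside $\mathcal C_g$. A microlocal parametrix \cite[\S18.1]{Ho} therefore gives
\begin{equation}\label{e:ell}
\|\Xi_\pm w''\|_\ell\le C\|w''\|_\ell^{\fp_g},\qquad g\in O_\pm .
\end{equation}
Apply Lemma~\ref{l:alg} with $O=O_+$. By Step 2, the functions $h-\sum D_ih$ and $(X_{g_i}-j_i)D_ih$ are small. By \eqref{e:step3} and \eqref{e:ell}, each $\Xi_+D_ih$ is small. The operator $\Xi_+$ is bounded for $|\cdot|$ uniformly in $t$, so $\Xi_+h$ is small. The same argument with $O_-$ applies to $\Xi_-h$. Hence $h$ is small.
\end{proof}

\subsection{Smoothing operators}

Let $\Pi_R$ be the spectral projection of the elliptic operator $-\sum Y_i^2$ for the interval $[0,R^2]$. It commutes with $\Ave$, and for $R\ge1$
\begin{equation}\label{e:Pi}
\|\Pi_Rw\|_j\le C_jR^j\|w\|,\qquad\|w-\Pi_Rw\|\le C_jR^{-j}\|w\|_j .
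\end{equation}

\begin{lemma}\label{l:smooth}
Given $m\ge1$ and $\ell$, there are linear operators $S_r:L^2(\hM)\to C^\infty(\hM)$, $r\ge1$, commuting with $\Ave$, such that
\[
\|S_rw\|_{j,r}\le C_j\|w\|,\qquad
\|w-S_rw\|\le C\big(r^{-m}\|w\|^\fs_m+|w|_{(\ell,\,r^{-K\ell})}\big).
\]
\end{lemma}

\begin{proof}
Take $\psi\in C_c^\infty(\fs)$, supported near $0$, with integral one and vanishing moments of orders $1,\dots,m-1$. Put
\[
Q_rw=\int_\fs\psi(Z)\,e^{Z/r}w\,dZ,\qquad S_r=Q_r\Pi_{r^K}.
\]
Taylor's formula gives $\|w-Q_rw\|\le Cr^{-m}\|w\|_m^\fs$. Together with \eqref{e:Pi}, this proves the second estimate.

If $D$ is a word of length $i$ in $U,X,V$, then $DQ_r$ is convolution with a function on $G_\fs$ that is supported in a fixed compact set and has $L^1$ norm at most $Cr^i$. Hence $\|DS_rw\|_j\le Cr^{i+Kj}\|w\|$. In a word in the rescaled fields we can move the letters from $\fs$ to the right, using $[r^{-1}Z,r^{-K}Y]=r^{-1}\cdot r^{-K}[Z,Y]$. This proves the first estimate.
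\end{proof}

\subsection{The splitting}

\begin{proof}[Proof of Theorem~\ref{t:split}]
We normalize $\cN=1$, take $k\ge2$, and write $r_+=r^{1+\beta}$.

\smallskip
\emph{Step 1: reduction to two generators.}
It suffices to prove \eqref{e:s2} together with
\begin{equation}\label{e:uonly}
\|F(u)-\nabla_u\cT_rF\|\le Cr^{c-\theta b}
\end{equation}
for some $\theta\in(0,1)$ independent of $\beta,K,b$. Indeed, let $\tilde F=F-\dd\cT_rF$. Then $\|\tilde F\|_2\le Cr^c$, and for $y\in\fl$
\[
\nabla_u\tilde F(y)-\tilde F([u,y])=\dd F(u,y)+\nabla_y\tilde F(u).
\]
By \eqref{e:uonly} and \eqref{e:int}, the right side has norm at most $Cr^{c-\theta b/2}$. The left side is $((\hat u+\nu)\tilde F)(y)$ for a nilpotent endomorphism $\nu$ of $\fl^*\otimes E$. So \eqref{e:p2} gives \eqref{e:s1}.

This argument applies equally to cochains on the abelian algebra $\R u+\R v$, and shows that it is enough to treat those. From now on we do so, leaving $\hM$ unchanged. We may also assume that $E$ is complex, since for real $E$ we can take real parts at the end.

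\smallskip
\emph{Step 2: $\dim E=1$.}
Here $\nabla_u=\hat u$ and $\nabla_v=\hat v+\chi$ with $\chi\in\C$. We require $K\beta\ge120/\theta_0$. Let $\ell$ be the least even positive integer with $K\beta\ell\ge\kappa b/2$. Then
\begin{equation}\label{e:ellb}
60\ell\le120+\theta_0\kappa b/4 .
\end{equation}
Choose integers $m\ge\max(30\ell,\,2b/\beta,\,b+K)$ and $k\ge\max(m+1,k_0)$. Put $\eta=r^{-b/2}$ and $\zeta=\chi\pm\eta$, with the sign chosen so that $|\mathrm{Re}\,\zeta|\ge\eta$. Define
\[
h=(\hat v+\zeta)^{-1}F(v),\qquad\cT_rF=S_{r_+}h .
\]
Write $f=F(u)$. Since $\hat uF(v)=(\hat v+\chi)f+\dd F(u,v)$,
\[
\hat uh=f+e,\qquad e=(\hat v+\zeta)^{-1}\big(\dd F(u,v)\mp\eta f\big).
\]
Thus $\|\hat uh\|\le C$, and Lemma~\ref{l:res} gives $\|e\|\le Cr^{c-\kappa b/2}$.

The resolvent commutes with $\fs$ and $\hat u$. So $h$ and $\hat uh$ are $\fs$-smooth, and
\begin{equation}\label{e:crude}
\|h\|^\fs_m\le C\eta^{-1}r^m\le Cr^{2m},\qquad\|\hat uh\|_m^\fs\le C\eta^{-1}r^{m+K}\le Cr^{2m}.
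\end{equation}
By \eqref{e:int}, $\|h\|_1^\fs\le Cr^2(1+\|h\|)$. Apply \eqref{e:p1} with its parameter equal to a small multiple of $r^{-2/\kappa}$, and absorb $\|h\|$ on the left. This gives $\|h\|\le Cr^{2/\kappa}$, so Lemma~\ref{l:smooth} proves \eqref{e:s2}. Interpolating again with \eqref{e:crude},
\[
\|h\|^\fs_{30\ell}+\|\hat uh\|^\fs_{30\ell}\le Cr^{2/\kappa+60\ell}.
\]

Let $t=r_+^{-K\ell}$. Then
\[
|\hat uh|_{(\ell,t)}\le\|e\|+t\|f\|_\ell\le\|e\|+Cr^{-K\beta\ell}\le Cr^{c-\kappa b/2}.
\]
Proposition~\ref{p:reg} and \eqref{e:ellb} give
\[
|h|_{(\ell,t)}\le Cr^{c-\theta_0\kappa b/2+60\ell}\le Cr^{c-\theta_0\kappa b/4}.
\]
Also $r_+^{-m}\|h\|_m^\fs\le Cr^{b/2-\beta m}\le Cr^{-b}$. By Lemma~\ref{l:smooth},
\[
\|h-\cT_rF\|\le Cr^{c-\theta_0\kappa b/4}.
\]
The function $\tilde f=f-\hat u\cT_rF=\hat u(h-\cT_rF)-e$ satisfies $\|\tilde f\|_1\le Cr^c$. Integrating by parts,
\[
\|\tilde f\|^2\le\|\hat u\tilde f\|\,\|h-\cT_rF\|+\|\tilde f\|\,\|e\|\le Cr^{c-\theta_0\kappa b/4}.
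\]
This is \eqref{e:uonly}.

\smallskip
\emph{Step 3: induction on $\dim E$.}
Since $u$ and $v$ commute, $E$ has a submodule $E'$ of codimension one. Identify $E''=E/E'$ with a linear complement of $E'$. Let $\theta',\theta''$ be the exponents for $E'$ and $E''$. Apply the theorem to these two modules with $\beta'$ in place of $\beta$, where $(1+\beta')^2=1+\beta$, and put $r'=r^{1+\beta'}\le r^2$.

Let $H''$ be obtained by applying $\cT_r$ to the image of $F$ in $C_0^1(E'')$, and regard it as $E$-valued. Write $F-\dd H''=F'+F''$ according to $E=E'\oplus E''$. Then
\[
\|F''\|\le Cr^{c-\theta''b},\qquad\|F'\|_{k,r'}+\|F''\|_{k,r'}\le Cr^c .
\]
Since $\dd F'=\dd F-\dd F''$, interpolation gives $\|\dd F'\|\le Cr^{c-\theta''b/2}$. With $b'=\theta''b/4$ we get
\[
\|F'\|_{k,r'}+(r')^{b'}\|\dd F'\|\le Cr^c .
\]
Let $H'$ be obtained from $F'$ by the theorem for $E'$, at scale $r'$ and with exponent $b'$. Take $k$ large enough for both applications. Then $\cT_rF=H'+H''$ satisfies \eqref{e:s1} and \eqref{e:s2}, with $\theta_1=\theta'\theta''/4$.
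\end{proof}

The resolvent of $\hat v$ is strongly continuous in $\phi$, and the smoothing operators do not depend on $\phi$. So, for fixed $r$ and $b$, the map $(\phi,F)\mapsto\cT_rF$ is continuous in the $C^\infty$ topology.

\subsection{Cohomology of $A$}\label{ss:ind}

In this subsection $\phi=\id$. Let $\cV$ be one of the $L$-modules $E$ and $C^\infty_0(M)\otimes E$, where the subscript indicates zero average. Choose finitely many local sections $\sigma_i$ of $L\to B$ and a subordinate partition of unity $\varpi_i$. Write $l=a_i(l)\sigma_i(Al)$ with $a_i(l)\in A$. For a cocycle $\gamma:A\to\cV$, the function
\begin{equation}\label{e:xi}
\xi(l)=\sum_i\varpi_i(Al)\,\gamma(a_i(l))
\end{equation}
satisfies
\begin{equation}\label{e:equiv}
\xi(al)=\gamma(a)+a\,\xi(l).
\end{equation}
Every smooth solution of \eqref{e:equiv} defines a cochain on $B$ by $F_\xi(y)(Al)=l^{-1}(y\xi)(l)$. We recall the following form of Shapiro's lemma.

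\begin{lemma}\label{l:shap}
The assignment $\gamma\mapsto F_\xi$ induces an isomorphism from $H^1(A,\cV)$ onto $H^1(\fl,C^\infty(B,\cV))$.
\end{lemma}

\begin{proof}
Lifting to $L$ and multiplying by $l$ identifies cochains on $B$ with $A$-equivariant $\cV$-valued differential forms on $L$. It carries $\dd$ to the exterior derivative and $F_\xi$ to $d\xi$. Two solutions of \eqref{e:equiv} differ by an equivariant function. Since $L$ is simply connected, every closed equivariant $1$-form has a primitive $\xi$, and this primitive satisfies \eqref{e:equiv} for some cocycle. Finally, for $w\in\cV$ the primitive $\xi-w$ is equivariant exactly when $\gamma(a)=w-aw$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coh}]
Let $E$ be $\R$ or $\fg$. We have $C^\infty(M,E)=E\oplus(C_0^\infty(M)\otimes E)$. By Lemma~\ref{l:shap}, it suffices to show that every closed $F\in C^1_0(E)$ is exact.

Apply Theorem~\ref{t:split} with $\beta=1$. Here $\cN$ is bounded in $r$. So $W_r=\cT_{2r}F-\cT_rF$ satisfies
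\[
\|\nabla_uW_r\|\le Cr^{c-\theta_1b},\qquad\|W_r\|_j\le C_jr^{c+2Kj}.
\]
Given $j\ge1$, inequalities \eqref{e:p2} and \eqref{e:int} yield $\|W_r\|_j\le C/r$ once $b$ is large. Then $\cT_{2^n}F$ converges in $\|\cdot\|_j$ to a solution of $\dd H=F$ with $\Ave H=0$. Such a solution is unique by \eqref{e:p2}. It therefore does not depend on $j$, and it is smooth.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:kam}

From now on $E=\fg$. We identify $C^0(\fg)$ with the vector fields on $\hM$ tangent to the fibers of $\hM\to B$, so that $\nabla_yH=[\hat y,H]$. We fix $\beta=\theta_1/2$ and a corresponding $K$, and we write $r_+=r^{1+\beta}$.

\subsection{Suspension and the commutator equation}\label{ss:susp}

Let $\tilde\rho$ be a smooth action close to $\rho$. For $x\in M$ and $l\in L$, let $\Psi(x,l)$ be the average of the points
\[
\big(\tilde\rho(a_i(l))x\big)\,\iota(\sigma_i(Al))
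\]
with weights $\varpi_i(Al)$. To form the average, embed $M$ in a Euclidean space, take the convex combination, and project to the nearest point of $M$.

When $l=\sigma_j(Al)$, this involves $\tilde\rho$ only on a compact subset of $A$, and all the points are close to $x\iota(l)$. Moreover $\Psi(x,al)=\Psi(\tilde\rho(a)x,l)$. So $\Psi$ is well defined, and $(x,l)\mapsto(Al,\Psi(x,l))$ identifies the suspension $M\times_AL$ of $\tilde\rho$ with $\hM$. The suspended $L$-action is generated by fields
\[
(y,y)+F^{\tilde\rho}(y),\qquad F^{\tilde\rho}\in C^1(\fg).
\]
Under this action $A$ preserves the fiber over the identity coset, and acts there by a smooth conjugate of $\tilde\rho$. We have $F^\rho=0$, and $\tilde\rho\mapsto F^{\tilde\rho}$ is continuous from the $C^{k+1}$ to the $C^k$ topology.

For the algebraic family, write $\iota_\lambda(a)=\exp(\gamma_\lambda(a)+O(|\lambda|^2))\,\iota(a)$, where the tangent cocycle $\gamma_\lambda$ is linear in $\lambda$. Let $\xi_\lambda$ be given by \eqref{e:xi}. Then $\Psi(x,l)=x\exp(\xi_\lambda(l))\iota(l)$ to first order in $\lambda$. Differentiating in $l$ gives, in every $C^k$ norm,
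\begin{equation}\label{e:first}
F^{\rho^\lambda}=F_{\xi_\lambda}+O(|\lambda|^2).
\end{equation}

Now let $\hat y$ be as in \eqref{e:phi}. For $F\in C^1(\fg)$, the map $y\mapsto\hat y+F(y)$ preserves brackets if and only if
\begin{equation}\label{e:flat}
\dd F(y,y')+[F(y),F(y')]=0 .
\end{equation}
We call such a pair $(\phi,F)$ \emph{flat}.

\subsection{Splitting for vector fields}

The subcomplex $\Lambda^*\fl^*\otimes C^\infty(B,\fg)$ is elliptic, because $L$ is transitive on $B$. If $B$ is a point, it is finite dimensional. Let $\Delta_\phi=\dd\dd^*+\dd^*\dd$ be its Laplacian. Choose $\delta_0>0$ below the positive spectrum of $\Delta_{\id}$, and let $\cP_\phi$ be the spectral projection of $\Delta_\phi$ for $[0,\delta_0]$. Let $\mathcal G_\phi$ be the inverse of $\Delta_\phi$ on the kernel of $\cP_\phi$, extended by zero on its range.

We shrink the neighborhood in which $\phi$ varies so that $\delta_0$ is never an eigenvalue. Then $\cP_\phi$ and $\mathcal G_\phi$ depend continuously on $\phi$, and we may assume $\|\cP_\phi-\cP_\id\|<1$. By Hodge theory and Lemma~\ref{l:shap}, the range $\mathcal H$ of $\cP_\id$ in degree one is isomorphic to $H^1(A,\fg)$. For $F\in C^1(\fg)$ we put $\cP F=\cP_\phi\Ave F$; this is an orthogonal projection.

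\begin{proposition}\label{p:vf}
For every $b>0$ there is $k$ with the following property. For $r\ge1$ and $F\in C^1(\fg)$ there is $H\in C^0(\fg)$, depending continuously on $(\phi,F)$, such that
\[
\cP\dd H=0,\qquad\|F-\cP F-\dd H\|\le Cr^{c-\theta_1b}\cN,\qquad\|H\|_{j,r_+}\le C_jr^c\cN ,
\]
where $\cN=\|F\|_{k,r}+r^b\|\dd F\|$.
\end{proposition}

\begin{proof}
Let $\bar F=\Ave F$ and $\bar H=\dd^*\mathcal G_\phi\Pi_{r_+^K}\bar F$, and put $H=\bar H+\cT_r(F-\bar F)$. The operators $\cP_\phi$ and $\mathcal G_\phi$ commute with $\dd$ and $\dd^*$. Hence $\cP\dd H=0$ and
\[
\bar F-\cP F-\dd\bar H=\dd\dd^*\mathcal G_\phi(1-\Pi_{r_+^K})\bar F+\dd^*\mathcal G_\phi\dd\bar F .
\]
By \eqref{e:Pi}, the right side has norm at most $C(r^{-K\beta k}+r^{-b})\cN$. Since $\fs$ annihilates functions on $B$, we also have $\|\bar H\|_{j,r_+}\le C_j\cN$. Take $k\ge b/\beta$, and apply Theorem~\ref{t:split} to $F-\bar F$.
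\end{proof}

\subsection{The conjugation operator and the iterative step}

Let $\psi_s$ be the flow of $H\in C^0(\fg)$, and define $F_s$ by
\[
\hat y+F_s(y)=\psi_s^*(\hat y+F(y)).
\]
If $(\phi,F)$ is flat, so is $(\phi,F_s)$. Differentiating in $s$,
\begin{equation}\label{e:transport}
\partial_sF_s=-\dd H+[H,F_s].
\end{equation}

\begin{proposition}\label{p:step}
There is $p_0$ such that for each integer $p\ge p_0$ there are $k(p)$ and $r(p)$ with the following property. Let $r\ge r(p)$, and let $(\phi,F)$ be flat with
\begin{equation}\label{e:hyp}
\|F\|\le3r^{-p},\qquad\|F\|_{k(p),r}\le1 .
\end{equation}
Then there is $H\in C^0(\fg)$, depending continuously on $(\phi,F)$, such that for $0\le s\le1$:
\begin{enumerate}
\item[(a)] $\|H\|_{C^j}\le r^{-1}$ for $j\le p/(4K)$;
\item[(b)] $\|\cP F_s-\cP F\|\le r_+^{-p-1}$ and $\|F_1-\cP F_1\|\le r_+^{-p-1}$;
\item[(c)] $\|F_s\|_{j,r_+}\le C_{j,p}\,r^{-\beta}(1+\|F\|_{j,r})$ for all $j$, and $\|F_s\|_{k(p),r_+}\le1$.
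\end{enumerate}
\end{proposition}

\begin{proof}
Here $C$ may depend on $p$, but $c$ does not. Take $H$ and $k\ge N$ from Proposition~\ref{p:vf} with $b=p$, and set $k(p)=pk$. By \eqref{e:int}, $\|F\|_{k,r}\le Cr^{1-p}$. By \eqref{e:flat} and the Sobolev inequality, $\|\dd F\|\le Cr^{c-2p}$. So $\cN\le Cr^{c-p}$, and
\begin{equation}\label{e:H}
\|H\|_{j,r_+}\le C_jr^{c-p},\qquad\|F-\cP F-\dd H\|\le Cr^{c-(1+\theta_1)p}.
\end{equation}
In particular $\|H\|_{C^j}\le C_jr^{c+2Kj-p}$. This gives (a) when $p_0$ and $r(p)$ are large.

Next we estimate $F_s$, using the rescaled fields at scale $r_+$. By \eqref{e:H} and the Sobolev inequality, if $p_0$ is large then every rescaled derivative of $r_+^KH$ and of each $Y_iH$ is bounded in the supremum norm, uniformly in $r$. The operator $[H,\cdot\,]$ is differentiation along $H$, plus multiplication by a matrix that is linear in $H$ and the $Y_iH$.

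Apply to \eqref{e:transport} a word $D$ of length at most $j$ in the rescaled fields. Their brackets have bounded coefficients, so
\[
\|\partial_sDF_s-H(DF_s)\|\le C_j\big(\|F_s\|_{j,r_+}+\|\dd H\|_{j,r_+}\big).
\]
Pair with $DF_s$, use that $\operatorname{div}H$ is bounded, and sum over $D$. Gronwall's inequality gives
\begin{equation}\label{e:gron}
\|F_s\|_{j,r_+}\le C_j\big(\|F\|_{j,r_+}+r^{c-p}\big).
\end{equation}
On passing from $r$ to $r_+$, each rescaled field is multiplied by at most $r^{-\beta}$. Hence $\|F\|_{j,r_+}\le\|F\|+r^{-\beta}\|F\|_{j,r}$. This proves the first part of (c), and the second part follows for large $r(p)$.

For $j=1$, \eqref{e:gron} gives $\|F_s\|_1\le Cr^{c-p}$, and so $\|[H,F_s]\|\le Cr^{c-2p}$. Integrating \eqref{e:transport},
\[
\|F_s-F+s\,\dd H\|\le Cr^{c-2p}.
\]
Since $\cP\dd H=0$, this and \eqref{e:H} bound both quantities in (b) by $Cr^{c-(1+\theta_1)p}$. As $\beta=\theta_1/2$, for large $p_0$ we have $(1+\theta_1)p-c\ge(1+\beta)(p+1)+1$. So (b) holds for large $r(p)$.
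\end{proof}

\subsection{Convergence of the iterative scheme}

We run the iteration for all parameters at once, and stop it for a given parameter when the obstruction $\cP F$ becomes too large. This is a version of the topological shooting method, and it requires no derivatives in the parameter.

\begin{proposition}\label{p:conv}
There is $k$ such that the following holds for all small $\e>0$. Let $(\phi_\omega,F_\omega)$ be a continuous family of flat pairs over a compact space $\Omega$, with $\|F_\omega\|_k\le\e$. Then there is a continuous map $\Phi$ on $\Omega$, with $\Phi(\omega)$ in the range of $\cP_{\phi_\omega}$, such that
\[
\|\Phi(\omega)-\cP F_\omega\|\le2\e^{1+\beta}.
\]
If $\Phi(\omega)=0$, then a smooth diffeomorphism of $\hM$ preserving each fiber pulls $\hat y+F_\omega(y)$ back to $\hat y$ for all $y\in\fl$.
\end{proposition}

\begin{proof}
Take $k=k(p_0)$, $r_0=\e^{-1/p_0}$ and $r_{n+1}=r_n^{1+\beta}$. We define integers $p_n$, with $p_{n+1}-p_n\in\{0,1\}$, and continuous flat families $F^{(n)}$ over $\Omega$, starting from $F^{(0)}=F$. Put
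\[
\e_n=r_n^{-p_n},\qquad\Omega_n=\{\omega:\|\cP F^{(n)}_\omega\|\le2\e_n\}.
\]
Then $\e_{n+1}\le\e_n^{1+\beta}\le\e_n/3$. We maintain the following property: $r_n\ge r(p_n)$, and on $\Omega_n$ the cochain $F^{(n)}$ satisfies \eqref{e:hyp} with $(p,r)=(p_n,r_n)$. It holds for $n=0$ when $\e$ is small.

Off $\Omega_n$ set $F^{(n+1)}=F^{(n)}$. On $\Omega_n$ take $H_n$ from Proposition~\ref{p:step}, and set
\[
F^{(n+1)}=(F^{(n)})_s,\qquad s=\min\big(1,\ 2-\|\cP F^{(n)}\|/\e_n\big).
\]
The new family is continuous, since $s=0$ on the boundary of $\Omega_n$. Put $p_{n+1}=p_n+1$ if $r_{n+1}\ge r(p_n+1)$ and $\|F^{(n+1)}\|_{k(p_n+1),r_{n+1}}\le1$ throughout $\Omega_n$. Otherwise put $p_{n+1}=p_n$. By (b),
\begin{equation}\label{e:cauchy}
\|\cP F^{(n+1)}-\cP F^{(n)}\|\le\e_{n+1}\quad\text{on }\Omega .
\end{equation}
On $\Omega_{n+1}$ we therefore have $\|\cP F^{(n)}\|\le3\e_{n+1}\le\e_n$. So $\Omega_{n+1}\subset\Omega_n$, and $s=1$ on $\Omega_{n+1}$. There (b) gives $\|F^{(n+1)}\|\le3\e_{n+1}$. The second inequality of \eqref{e:hyp} follows from (c) or from the choice of $p_{n+1}$. This completes the induction.

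We claim that $p_n\to\infty$. Suppose instead that $p_n=p$ for all large $n$. Let $x_n$ be the supremum of $\|F^{(n)}\|_{k(p+1),r_n}$ over $\Omega_{n-1}$, taken to be zero if that set is empty. It is finite by compactness. By (c), $x_{n+1}\le Cr_n^{-\beta}(1+x_n)$, so $x_n\to0$. But then our rule increases $p_n$, a contradiction.

By \eqref{e:cauchy}, the limit $\Phi=\lim\cP F^{(n)}$ is continuous and satisfies the stated estimate. Suppose that $\Phi(\omega)=0$. Then $\|\cP F_\omega^{(n)}\|\le\sum_{m>n}\e_m\le\e_n$ for all $n$. So $\omega$ lies in every $\Omega_n$, with $s=1$ at every step, and $\|F^{(n)}_\omega\|\to0$.

Since $p_n\to\infty$, (a) gives $\sum_n\|H_n\|_{C^j}<\infty$ for every $j$. Consider the time-dependent vector field equal to $-H_n$ on $[n,n+1)$. It is integrable in time in every $C^j$ norm, so its time-$n$ maps converge in $C^\infty$ to a diffeomorphism. The inverse of the time-$n$ map pulls $\hat y+F_\omega(y)$ back to $\hat y+F_\omega^{(n)}(y)$. Passing to the limit proves the last assertion.
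\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For small $\omega=(\lambda,\mu)$, put $\phi_\omega=\phi_\mu$ and
\[
F_\omega(y)=\phi_\mu^{-1}y-y+F^{\tilde\rho^\lambda}(\phi_\mu^{-1}y).
\]
Then $\hat y+F_\omega(y)$ is the generator of the suspension of $\tilde\rho^\lambda$ that corresponds to $\phi_\mu^{-1}y$. So these pairs are flat.

Write $\phi_\mu=\id+\dot\phi_\mu+O(|\mu|^2)$ on $\fl$. For the unperturbed family $\tilde\rho^\lambda=\rho^\lambda$, formula \eqref{e:first} gives
\[
F_\omega=\dot F_\omega+O(|\omega|^2),\qquad\dot F_\omega=F_{\xi_\lambda}-\dot\phi_\mu .
\]
The constant cochain $\dot\phi_\mu$ equals $F_\xi$, where $\xi:L\to\fg$ is the cocycle tangent to $\iota\circ\phi_\mu$. This $\xi$ satisfies \eqref{e:equiv} with $\gamma=\xi|_A$. By Lemma~\ref{l:shap} and the hypothesis, the linear map $\omega\mapsto\cP_\id\dot F_\omega$ is onto $\mathcal H$. Restrict $\omega$ to a subspace on which this map is an isomorphism, and use it to identify that subspace with $\mathcal H$.

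Let $\Omega\subset\mathcal H$ be a closed ball about $0$ of small radius $\delta$, so that $|\lambda|,|\mu|\le\varrho$ on $\Omega$. Let $k$ be as in Proposition~\ref{p:conv}. If $\tilde\rho^\lambda$ is close enough to $\rho^\lambda$ in $C^{k+1}$, then $\|F_\omega-\dot F_\omega\|_k\le C\delta^2$ on $\Omega$. Proposition~\ref{p:conv} applies with $\e=C\delta$. Since $\cP_\phi$ is continuous in $\phi$, for small $\delta$ we get
\[
\|\cP_\id\Phi(\omega)-\omega\|\le\delta\quad\text{on }\Omega .
\]
By Brouwer's theorem, $\omega\mapsto\omega-\cP_\id\Phi(\omega)$ has a fixed point. As $\cP_\id$ is injective on the range of $\cP_\phi$, we have $\Phi(\omega)=0$ at that point.

For this $\omega$, the suspension of $\tilde\rho^\lambda$ is smoothly conjugate to the $L$-action with generators $(y,\phi_\mu y)$, by a map preserving each fiber. Restricting to $A$ and to the fiber over the identity coset proves the theorem.
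\end{proof}

\subsection{Constant cohomology and the finite dimensional families}

In both corollaries $L$ is unipotent, so $\fg\rtimes L$ is a simply connected nilpotent group. A continuous homomorphism from a closed cocompact subgroup of $L$ to such a group extends uniquely to $L$ \cite[Theorem~2.11]{Rag}. Hence every cocycle $A\to\fg$ extends to $L$, and it suffices to find families that span $H^1(\fl,\fg)$.

\begin{proof}[Proof of Corollary~\ref{c:sl2}]
Condition (HR) holds with $u=U_1$ and $v=U_2$. Let $F$ be a cocycle of $\fl$ with values in the $i$-th factor of $\fg$. After subtracting a coboundary, $F(U_i)\in\R V_i$. For $j\ne i$ the cocycle identity reads $[U_i,F(U_j)]=0$, so $F(U_j)\in\R U_i$. These cocycles are the derivatives of $\iota_\lambda$. Apply Theorem~\ref{t:main} with $n_2=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:horo}]
(1) Condition (HR) holds. A cocycle $\fl\to\fg$ with values in $\fl$ is a derivation, so it is tangent to automorphisms of $L$. By Theorem~\ref{t:main} with $n_1=0$, it suffices to show that every class has such a representative. We may check this after complexification.

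Consider a complex simple Lie algebra $\fg'$, graded by a nonempty set $\Sigma$ of simple roots, with positive part $\fn$ and highest root $\tilde\alpha$. By Kostant's theorem \cite{Ko}, $H^0(\fn,\fg')$ is the top graded piece of $\fg'$. The same theorem shows that $H^1(\fn,\fg')$ is a sum of irreducible modules for the Levi factor, with highest weights
\[
\tilde\alpha-(\langle\tilde\alpha,\alpha^\vee\rangle+1)\alpha,\qquad\alpha\in\Sigma .
\]
Their degrees are $\deg\tilde\alpha-\langle\tilde\alpha,\alpha^\vee\rangle-1$. By the tables of highest roots, a negative degree occurs only if $\Sigma$ consists of a single end node of $A_n$, or of the short end node of $C_n$. (This computation is classical; see \cite{Y}.) In all other cases, each class has a representative that does not lower degrees, and so takes values in $\fn$.

The Satake diagrams show that the two exceptional parabolic subalgebras are defined over $\R$ only in the split forms. So they can arise only when $\fg$ is split or complex. The roots of $\fl$ are then, up to symmetry, the $e_1-e_j$ in type $A$, and the $e_1\pm e_j$ and $2e_1$ in type $C$. No two of these are strongly orthogonal, so our hypothesis excludes the exceptional cases.

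This settles the case in which $\fg_\C$ is simple. If $\fg_\C$ has two simple factors, the K\"unneth formula adds only classes with values in the spaces $H^0(\fn,\fg')\subset\fn$, and the conclusion is the same.

(2) Let $\Sigma$ be the set of simple roots in $\fl$. If $\Sigma$ contains $e_i-e_{i+1}$ with $1<i<n-1$, this root is strongly orthogonal to $e_1-e_n$. If $\Sigma$ consists of both end nodes, they are strongly orthogonal to each other. In these cases (1) applies.

Otherwise, up to an automorphism of $G$, the algebra $\fl$ is spanned by the matrix units $E_{1j}$, $2\le j\le n$. The matrices $E_{1j}+\e(E_{jj}-\frac1nI)$ commute, and define actions of $A$ that converge to $\rho$ as $\e\to0$. For $\e\ne0$ their derivatives grow exponentially, so they are not smoothly conjugate to any unipotent action.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:alg}}

The Casimir element $\Box=(X+1)^2+4VU$ acts as $n^2$ on the irreducible module $W_n$ of dimension $n$. Let $J\subset\cU$ be the annihilator of $W_1\oplus\dots\oplus W_\ell$. We first show that
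\begin{equation}\label{e:J}
\cU=\cU_{2\ell}+J,\qquad J\cap\cU_d\subset I_{3d}.
\end{equation}

Let $\mathcal Y_m$ be the span of $(\ad V)^aU^m$, $0\le a\le2m$; it is an irreducible module for $\ad\fs$. The Poincar\'e--Birkhoff--Witt theorem and the decomposition of polynomials in three variables into harmonic ones give
\[
\cU_d=\bigoplus_{2i+m\le d}\Box^i\mathcal Y_m .
\]
Let $q_m(z)=\prod_{m<n\le\ell}(z-n^2)$, so that $q_m=1$ for $m\ge\ell$. The element $U^m$ is nonzero on $W_n$ exactly when $n>m$. Hence $q(\Box)U^m\in J$ if and only if $q_m$ divides $q$. Division by $q_m$ shows that $\cU/J$ is spanned by the spaces $\Box^i\mathcal Y_m$ with $i+m<\ell$. This proves the first part of \eqref{e:J}.

From $[U^{m+1},V]=(m+1)(X-m)U^m$ we obtain
\[
\big(\Box-(m+1)^2\big)U^m=\frac{X+m+2}{m+1}\,[U^{m+1},V]+4VU^{m+1}.
\]
Multiplying by $q_{m+1}(\Box)$ and using downward induction, we find $q_m(\Box)U^m\in I_{2(\ell-m)}$ for $m\le\ell$. Therefore every highest weight vector $q(\Box)U^m$ of the $\ad\fs$-module $J\cap\cU_d$ lies in $I_d$; for $m>\ell$ this is immediate. The module is spanned by the images of these vectors under $(\ad V)^a$ with $a\le2d$, and $\ad V$ maps $I_e$ into $I_{e+1}$. This proves the second part of \eqref{e:J}.

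Under left multiplication, $\cU/J$ is a finite dimensional $\fs$-module, hence a representation of $\SL(2,\R)$. It is spanned by the translates of its highest weight vectors. By analyticity, translates by elements of $O$ suffice. So the class of $1$ is a finite sum of vectors, the $i$-th of which is an eigenvector of $\Ad(g_i)X$, for some $g_i\in O$, with an integer eigenvalue $j_i\ge0$. Represent these vectors by elements $D_i\in\cU_{2\ell}$. Then $1-\sum D_i$ and $(\Ad(g_i)X-j_i)D_i$ belong to $J\cap\cU_{2\ell+1}\subset I_{9\ell}$.\qed

\end{document}
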